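\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\dd}{{\rm d}}
\newcommand{\dlog}{\dd\log}
\newcommand{\End}{\operatorname{End}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\bH}{{\mathbf H}}

\begin{document}

\title{Effective bounds for the denominators of $G$-functions coming from geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\sum a_nz^n\in\Qbar[[z]]$ be a solution of a geometric differential operator $L$ of order $\mu$. Fischler and Rivoal proved that the denominator of $a_n$ divides ${\rm lcm}\{1,\ldots,bn+b_0\}^{\mu-1}C^{n+1}$. Their constant $C$ involves the primes at which the generic radius of solvability of $L$ is less than $1$, and these are controlled through a geometric model of $L$. We prove that they can be bounded from $L$ alone: the radius is $1$ at every place where the operator has good reduction, provided the residue characteristic is large in terms of the order, the number of singularities and the ramification index. This makes Katz's nilpotence theorem effective, gives an explicit $C$, and allows a single prime to certify that an operator does not come from geometry. We also prove that a Gauss-Manin connection of rank $m$ has radius $1$ at every prime $p>m+1$, however bad its reduction, and we bound the radius at the other primes, optimally for odd $p$.
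\end{abstract}

\section{Introduction}

A holonomic series $g(z)=\sum_{n\ge0}a_nz^n\in\Qbar[[z]]$ is a $G$-function, in Siegel's sense, if the conjugates of $a_n$ and the common denominator of $a_0,\ldots,a_n$ grow at most geometrically. Algebraic functions are examples, by Eisenstein's theorem. So are the power series solutions of {\em geometric operators}, that is, operators whose irreducible factors over $\Qbar(z)$ are subquotients of Gauss-Manin connections $\bH=H^i_{\rm dR}(X/\Qbar(z))$ with $X$ smooth and proper \cite{Andre}. According to the Bombieri-Dwork conjecture there are no other $G$-functions.

Let $\K$ be a number field and
$$L=B_\mu(z)\Big(\frac{\dd}{\dd z}\Big)^\mu+\cdots+B_0(z),\qquad B_i\in\calO_\K[z],\quad B_\mu\ne0 .$$
We write $S$ for the set made of $\infty$ and of the points where some local solution of $L$ is not holomorphic. For a place $v$ above a prime $p$, normalized by $|p|_v=1/p$, we denote by $e_v$ its ramification index and by $R_v(L)\le1$ the generic radius of solvability of $L$ \cite{DGS}.

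If $L$ is geometric, then $R_v(L)=1$ for all but finitely many $v$ \cite{Andre}, which refines Katz's theorem on the nilpotence of $p$-curvatures \cite{Katz}. Fischler and Rivoal \cite[Theorem 2]{FR} deduced from this that if $Lg=0$, then
\begin{equation}\label{eq:FR}
D_{bn+b_0}^{\mu-1}\,C^{n+1}a_n\ \mbox{ is an algebraic integer for all }n\ge0,
\end{equation}
for some $b_0$ and $C$. Here $D_n={\rm lcm}\{1,\ldots,n\}$ and $b$ is the least common denominator of the exponents of $L$ at $0$.

Diophantine applications require the value of $C$, hence a list of the exceptional places. The classical proofs only say that these lie among the bad primes of some family of varieties and of some factorization of its cohomology, and neither is bounded in terms of $L$. Our main result is that good reduction of the operator itself is enough.

\begin{theo}\label{th1}
There is an effectively computable constant $c(\mu,d)$ with the following property. Let $L$ be a geometric operator of order $\mu$ with $\# S\le d$. Let $v$ be a place above a prime $p>c(\mu,d)\,e_v$, and assume that the points of $S$ have distinct reductions in $\mathbb P^1$ at a place of $\Qbar$ above $v$. Then
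$$R_v(L)=1\qquad\mbox{or}\qquad R_v(L)\le p^{-p/(p-1)}.$$
If moreover all the $B_i/B_\mu$ have Gauss norm at most $1$ at $v$, then $R_v(L)=1$; in particular the $p$-curvature of $L$ at $v$ is nilpotent.
\end{theo}

Nothing is assumed about the variety from which $L$ comes. If a Betti number of this variety is known, we can instead drop every assumption on the place. Say that $L$ has {\em geometric rank at most} $m\ge1$ if each irreducible factor of $L$ occurs in a Gauss-Manin connection $\bH$ whose quotient by its largest trivial submodule has rank at most $m$. For $p\le m+1$, let $k_p$ be the largest $k$ such that $p^{k-1}(p-1)\le m$, with $m$ replaced by $2m$ if $p=2$. We put
$$C_m=\prod_{p\le m+1}p^{\,k_p+\frac1{p-1}}=e^{m(1+o(1))}.$$

\begin{theo}\label{th2}
If $L$ has geometric rank at most $m$, then $R_v(L)\ge|C_m|_v$ for every finite place $v$. In particular $R_v(L)=1$ as soon as $p>m+1$. The bound is optimal for every $m$ and every odd $p$.
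\end{theo}

These two results give an effective Eisenstein theorem for geometric operators. Let $\Delta$ be a positive integer divisible, in the ring of algebraic integers, by
\begin{itemize}
\item every prime $p\le c(\mu,1+\deg B_\mu)\,[\K:\Q]$;
\item the leading coefficient $q_1$ and the lowest non-zero coefficient $q_0$ of $B_\mu$;
\item $q_1(\alpha-\alpha')$ for any two distinct roots $\alpha,\alpha'$ of $B_\mu$.
\end{itemize}
By Theorem \ref{th1}, if $L$ is geometric then $R_v(L)=1$ for all $v\nmid\Delta$.

\begin{theo}\label{th3}
Let $\sum a_nz^n\in\Qbar[[z]]$ be a solution of a geometric operator $L$. For each of the following values of $C$, there are positive integers $b_0,c_0$ such that $c_0D_{bn+b_0}^{\mu-1}C^na_n$ is an algebraic integer for all $n\ge0$.
\begin{enumerate}
\item[$(i)$] $C=\Delta^{\mu+2}$.
\item[$(ii)$] $C=\Delta_0C_m^{b\mu}$, where $L$ has geometric rank at most $m$ and $\Delta_0\neq0$ is an algebraic integer such that $\Delta_0/\alpha$ is integral for all $\alpha\in S\setminus\{0,\infty\}$. If $0\notin S$, one may take $C=\Delta_0C_m$.
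\end{enumerate}
\end{theo}

We do not prove \eqref{eq:FR} for an arbitrary $G$-function. This remains open, although under the Bombieri-Dwork conjecture Theorem \ref{th3} covers all of them.

In \S\ref{sec2} we discuss earlier work and the problem of recognizing $G$-operators. The three theorems are proved in \S\S\ref{sec3}, \ref{sec4} and \ref{sec5}, and \S\ref{sec6} contains examples.

\section{Some comments}\label{sec2}

For algebraic functions, Dwork and Robba \cite{DR79} showed that the $p$-adic radius of convergence is the natural one when the degree of the function is less than $p$, and Dwork and van der Poorten \cite{DvdP} bounded the Eisenstein constant. Theorems \ref{th2} and \ref{th3}$(ii)$ are the counterparts of these results for periods, with a Betti number in place of the degree. Theorem \ref{th1} involves neither quantity, and we know of no earlier statement of this kind for arbitrary order. For order one, effective results on $p$-curvatures can be found in \cite{FP}.

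To find out whether an operator comes from geometry, one often computes some of its $p$-curvatures. As a footnote in \cite[\S2]{FR} points out, finitely many such computations could so far give only an indication. Theorem \ref{th1} turns a negative answer into a proof: {\em if the $p$-curvature of $L$ is not nilpotent at one place $v\nmid\Delta$, then $L$ is not geometric.}

It is also observed in \cite{FR} that no procedure is known to decide whether $L$ is a $G$-operator. We use this term in the sense of \cite{Andre}, where it amounts to $\sum_v\log(1/R_v(L))<\infty$.

\begin{coro}
If the Bombieri-Dwork conjecture holds, there is an algorithm which decides whether a given operator, of any order, is a $G$-operator.
\end{coro}

\begin{proof}
Run two searches in parallel. The first one lists the Gauss-Manin connections of smooth projective varieties over $\Qbar(z)$, factors them, and stops when all the factors of $L$ have appeared. It stops exactly when $L$ is geometric.

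For the second one, define matrices $G_n$ by $Y^{(n)}=G_nY$, where $Y$ solves the companion system of $L$. The search looks for $v\nmid\Delta$ and $n\ge1$ such that $G_n/n!$ has Gauss norm greater than $n^{\mu-1}$. By the Dwork-Robba bound \cite[Chapter IV]{DGS}, such an $n$ exists if and only if $R_v(L)<1$. So this search stops if $L$ is not a $G$-operator, and by Theorem \ref{th1} it does not stop if $L$ is geometric.
\end{proof}

Geometry enters our proofs only through the $p$-adic monodromy theorem for imperfect residue fields, due to Morita \cite{Morita} and Ohkubo \cite{Ohkubo}. Relative forms of that theorem are studied in \cite{Shimizu,DMY,Du}; we do not use them. We combine it with a weight argument, which is that of Crew's theorem on isocrystals of rank one \cite{Crew}.

Here is the idea of the proof of Theorem \ref{th1}. If $R_v(L)$ lies in the forbidden interval, then near the Gauss point the solutions have exponential factors $\exp(H)$, where $H$ reduces, after normalization, to a non-constant function on a complete curve. We show that this function can have no pole. This step was suggested by Kato's integrality theorem for refined Swan conductors \cite{Kato}. As we have no \'etale sheaf to which that theorem applies, we prove a maximum principle for differential modules (Proposition \ref{propmax}).

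\section{Proof of Theorem \ref{th1}}\label{sec3}

In this section $K$ is a finite extension of $\Q_p$, with residue field $k$, ramification index $e$ and maximal unramified subfield $K_0$. We make unramified extensions of $K$ without comment. Logarithms of real numbers are in base $p$, and $\eps=1/(p-1)$.

\subsection{Radii of convergence}\label{sub31}

Let $M$ be a differential module of rank $n$, defined at a point $\xi$ of type 2 or 3 of the Berkovich line. We write its intrinsic subsidiary radii as $p^{-f_i}$, with $f_1\ge\cdots\ge f_n\ge0$, and put
$$f(M)=f_1,\qquad s(M)=\max(f_1-\eps,0),\qquad \Phi_i=f_1+\cdots+f_i .$$
The module is {\em solvable} if $f(M)=0$. At the Gauss point, $R_v(L)=p^{-f}$.

On an annulus with coordinate $x$, we regard these numbers as functions of $r$, evaluated at the Gauss norm $|\cdot|_r$ of radius $p^{-r}$. Let $\theta=x\,\dd/\dd x$. We denote by $\calL(\beta)$ the rank one module with connection $\dd+\beta$, and also write $\calL(\lambda)$ when $\beta=\lambda\,\dd x/x$. We use the following facts.

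\begin{enumerate}
\item[(R1)] If $M$ is given by a monic operator $\sum P_j(\dd/\dd x)^j$, then
$$\textstyle\sum_i\max(f_i-\eps,0)=\log\max_j|x^{n-j}P_j|_r .$$
In particular $s(\calL(\lambda))=\log^+|\lambda|_r$. See \cite[\S6.5]{Ked}.

\item[(R2)] We have $f(M^\vee)=f(M)$ and $f(M\otimes N)\le\max(f(M),f(N))$. The $f_i$ of a module are those of its constituents. They are unchanged by extension of constants and by tame pull-back. If $p\nmid l$ then $f(\calL(\beta/l))=f(\calL(\beta))$. See \cite[Chapters 6 and 9]{Ked}.

\item[(R3)] The $\Phi_i$ are continuous and piecewise affine along segments. On an annulus they are convex, and $\Phi_n$ has integer slopes. Suppose $M$ is defined near a point of type 2 where $f_i>0$, and let $\sigma_c$ be the outgoing slope of $\Phi_i$ in the direction $c\in\mathbb P^1(\bar k)$. Then $\sum_c(\sigma_c+i)\ge2i$, and $\sigma_c+i\le0$ if $M$ is defined on the whole residue disk of $c$. See \cite[Theorem 11.3.2]{Ked} and \cite{Pulita}.

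\item[(R4)] For $\tau\ge0$, a module over the local ring $\calO_\xi$ of a type 2 point is the direct sum of a module with all $f_i\le\tau$ and a module with all $f_i>\tau$ (see \cite{DR77} and \cite[Theorem 4.1.1]{PP}). The same holds on an open annulus, if the number $i$ of indices with $f_j>\tau$ is constant and $\Phi_i$ is affine \cite[Theorem 12.4.2]{Ked}.

\item[(R5)] A module $M$ on an annulus with $f(M)<\eps$ everywhere is the pull-back under $x\mapsto x^p$ of a unique module $M'$ with $f(M')<p\eps$, its {\em antecedent}. Whenever $f(M')<p\eps$, the pull-back $M$ of $M'$ satisfies $f_i(M',pr)=pf_i(M,r)$. See \cite[\S10.4]{Ked}.
\end{enumerate}

Let $\xi$ be of type 2. Then $\calO_\xi$ is a henselian field, with completion $\calH(\xi)$. Call a finite extension $F$ of $\calO_\xi$ {\em reduced} if $|F|=|K|$ and its residue field is the function field of a smooth projective geometrically connected curve $\Sigma$ over $k$. Such an $F$ is the union of the Monsky-Washnitzer algebras of the affine open subsets of $\Sigma$. Any $F$ becomes reduced after a finite extension of $K$ \cite{Epp}.

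Suppose that $\xi$ is the Gauss point and that $F/\calO_\xi$ is Galois, of degree dividing $\mu!$ with $\mu<p$. By Abhyankar's lemma, an extension of $K$ of degree bounded in terms of $\mu$ makes $F$ reduced. Each point $y\in\Sigma$ then has a parameter $w$ with $w^l=x-c$ or $w^l=1/x$, where $l\mid\mu!$. Elements of $F$ expand at $y$ as Laurent series in $w$ with bounded coefficients, which converge on a {\em thin annulus}, that is, for all small $r>0$. The norm of an element is the maximum of the norms of these coefficients.

\subsection{The input from geometry}

Say that a differential module $M$ over $\calO_\xi$ is {\em admissible} if:
\begin{enumerate}
\item[(S)] it becomes solvable over the completion $\widehat F$ of some reduced finite extension $F$;
\item[(T)] for every finite extension $F$ and every submodule $N\subset M\otimes F$, we have $\det N\simeq\calL(\beta)$ with $\beta\in\dd F+\Q\,\dlog F^\times$.
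\end{enumerate}
Both conditions can be tested after a finite extension; for (T), take the trace of $\beta$. Hence admissibility passes up and down along finite \'etale maps, and in particular to antecedents. A module on an open set is admissible if it is so at every point of type 2.

\begin{prop}\label{propgeo}
The module $V$ of a geometric operator is admissible.
\end{prop}

\begin{proof}
After enlarging $K$, the constituents of $V$ are subquotients of a direct sum $\bH$ of Gauss-Manin connections. By \cite[Theorem 1.10]{Scholze}, $\bH$ is the connection associated with a de Rham $\Z_p$-local system, given by relative \'etale cohomology. Evaluate this comparison on the universal pro-finite \'etale cover of an affinoid with Shilov point $\xi$, and extend scalars to the de Rham period ring of $\calH(\xi)$. We find a de Rham representation $\mathbb V$ of the Galois group of $\calH(\xi)$ such that $D_{\rm dR}(\mathbb V)=\bH\otimes\calH(\xi)$ as differential modules.

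Over any complete discretely valued field of mixed characteristic, de Rham representations are potentially semi-stable \cite{Morita,Ohkubo}. So $\mathbb V$ is semi-stable over $\widehat F$, where $F$ is reduced and may be taken to contain any given finite extension. Let $q=\#k$, let $t\in F$ lift a separating element of $k(\Sigma)$, and let $\varphi$ be the $K$-linear lift of the $q$-Frobenius with $\varphi(t)=t^q$. The Frobenius of $D_{\rm st}(\mathbb V)$ gives a horizontal isomorphism
$$\varphi^*(\bH\otimes\widehat F)\simeq\bH\otimes\widehat F.$$
A module with a Frobenius structure is solvable \cite[\S17.2]{Ked}, which proves (S).

Let $N\subset V\otimes F$ have rank $n$ and determinant $\calL(\beta)$. Over $\widehat F$, the module $\calL(\beta)$ and all its pull-backs by powers of $\varphi$ are among the finitely many constituents of $\bH^{\otimes n}$. Hence $\varphi^{a}\beta-\varphi^{a'}\beta=\dlog u$ for some $a>a'$ and $u\in\widehat F^\times$. Write $u=u_0\exp(\eta)$ with $u_0\in F$ and $\eta\in\widehat F$ small. The form $\dd\eta$ is defined over $F$. So the polar parts of $\eta$ vanish at almost all points of $\Sigma$ and overconverge at the others, which means that $\eta\in F$.

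In the first Monsky-Washnitzer cohomology group of a small affine open subset of $\Sigma$, we thus have $(\varphi^a-\varphi^{a'})[\beta]=[\dlog u_0]$. Moreover $\varphi[\dlog u_0]=q[\dlog u_0]$. By Weil's theorem the eigenvalues of $\varphi$ on this group have modulus $q^{1/2}$ or $q$, so $\varphi^a-\varphi^{a'}$ is injective. Therefore $[\beta]=[\dlog u_0]/(q^a-q^{a'})$, which proves (T).
\end{proof}

\begin{lem}\label{lemdisk}
If $M$ satisfies {\rm (S)}, its restriction to the generic disk $D$ of $\xi$ is trivialized by a finite \'etale Galois cover $D'\to D$, where $D'$ is an open disk and the Galois group is a $p$-group.
\end{lem}

\begin{proof}
We may assume that $\xi$ is the Gauss point and that the field $F$ of (S) is Galois. Take $t$ as above and $\widehat F$ as field of constants. The Taylor expansion of $x$ with respect to $t$ maps the generic disk $D'$ of $F$ to $D$. This map is \'etale, because $\dd x/\dd t$ is invertible in $F$. Its reduction shows that it is finite, of degree the inseparable degree of $k(\Sigma)/k(x)$. This power of $p$ is the order of the inertia group. The latter acts faithfully by deck transformations, through the Taylor expansions of the conjugates of $t$. Finally $M$ is trivial on $D'$ by (S).
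\end{proof}

\subsection{Decomposition into blocks}\label{sub33}

If $N$ has rank $n<p$, a {\em mean form} of $N$ is a form $\beta$ with $\det N\simeq\calL(n\beta)$. It is unique up to $\frac1n\dlog$ of a unit, and
\begin{equation}\label{eq:mean}
f(\calL(\beta))\le f(N),\qquad f(N\otimes\calL(-\beta))\le f(\End N).
\end{equation}
The first inequality follows from (R2). For the second one, consider an open disk on which $\End N$ is trivial. There $N\otimes\calL(-\beta)$ is a sum of copies of a rank one module whose $n$-th power is trivial. This module is itself trivial, since a unit on a disk has an $n$-th root up to a constant.

\begin{lem}\label{lemblocks}
Let $M$ be admissible of rank $\mu<p$, over $\calO_\xi$ or over an open annulus. Let $\End M=A\oplus A'$ be a decomposition as in {\rm (R4)}, with $f(A)\le\tau$. In the first case, make a suitable Galois extension of degree dividing $\mu!$. In the second case, make the substitution $x=w^{\mu!}$ and a suitable extension of $K$ of degree at most $\mu!$. Then $M=\bigoplus_aM_a$ with $A=\bigoplus_a\End M_a$.
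\end{lem}

We call the $M_a$ the {\em blocks} of $M$ for the threshold $\tau$.

\begin{proof}
A representation of a $p$-group of dimension less than $p$ is a sum of characters. By Lemma \ref{lemdisk}, on the generic disk of a type 2 point (of the skeleton, for an annulus), $M$ is thus a sum of rank one modules $\chi_i$. Write $i\sim j$ if $\chi_i\chi_j^{-1}$ is trivial on the concentric disk of relative radius $p^{-\tau}$. This is an equivalence relation, and $A$ restricts to $\bigoplus_{i\sim j}{\rm Hom}(\chi_j,\chi_i)$.

It follows that the centralizer $Z$ of $A$ is a commutative horizontal subalgebra of rank at most $\mu$, whose centralizer is $A$. Its discriminant is horizontal and non-zero, so $Z$ is \'etale, and it is tame since $\mu<p$. It splits after the stated base change; for annuli see \cite[Theorem 6.3.5]{Ber}. Its primitive idempotents are horizontal and define the $M_a$.
\end{proof}

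Now let $M$ be admissible of rank $\mu<p$ on the punctured open unit disk, with $f(M,r)=0$ for large $r$. By convexity, $f(M,r)$ decreases strictly as long as it is positive. Put
$$\Gamma(r)=\sum_i\max\big(f_i(\End M,r)-\eps,0\big)=\max_{0\le i\le\mu^2}\big(\Phi_i(\End M,r)-i\eps\big).$$
This function is convex and non-increasing. By (R1), its affine pieces have integer slopes and constant terms in $\frac1e\Z$. We say that $M$ has {\em complexity at most} $N$ if these slopes are at least $-N$. In that case
\begin{equation}\label{eq:breaks}
\mbox{the break points of $\Gamma$ lie in }\frac1{e\,N!}\Z .
\end{equation}

On an open interval where $\Gamma$ is affine, each convex function $\Phi_i-i\eps\le\Gamma$ either equals $\Gamma$ or never meets it. So (R4) applies with $\tau=\eps$, and $M$ has blocks for this threshold on the corresponding annulus.

Suppose that $M$ is also defined near a type 2 point $\xi$ bounding this annulus, with decomposition $\End M=A_\xi\oplus A'_\xi$ for the same threshold. Close to $\xi$, all the $f_i(A'_\xi)$ still exceed $\eps$, so $A\subset A_\xi$ there. Taking centralizers, we see that
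\begin{equation}\label{eq:persist}
\mbox{each block at $\xi$ extends to the annulus, as a sum of blocks.}
\end{equation}

\subsection{Primitives and their polar parts}

\begin{lem}\label{lemprim}
Let $F$ be a reduced tame extension as in \S\ref{sub31}. If $\beta\in\dd F+\Q\,\dlog F^\times$ and $f(\calL(\beta))<1+\eps$, then $\beta=\dd H+\kappa\,\dlog u$ with $H\in F$, $u\in F^\times$ and $\kappa\in\Z_{(p)}$.
\end{lem}

\begin{proof}
Write $\beta=\dd H+\kappa\,\dlog u$ with $\kappa\in\Q$ and $|u|=1$. The logarithm of an element of $F$ congruent to $1$ lies in $F$, so only the reduction $\bar u$ matters. If $\bar u$ is constant we may take $\kappa=0$. Otherwise we may assume, after changing $\kappa$, that $\bar u$ is not a $p$-th power.

At a point of $\Sigma$ write $\dlog\bar u=\sum b_nw^n\,\dd w/w$. Some $b_n$ is non-zero, and $b_{p^jn}=b_n^{p^j}$ for all $j$. The coefficients of $\dd H$ of index $p^jn$ tend to $0$. Hence $|\kappa|\le|\beta|$, and $|\beta|<p$ by (R1).
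\end{proof}

For a Laurent series $H$, let $H^-$ be the sum of its terms of negative degree, and $|H|$ the supremum of the norms of its coefficients.

\begin{lem}\label{lempolar}
Assume $e<p-1$, and let $\delta>2/p$. Let $\lambda=\sum\lambda_nx^n$ satisfy $|\lambda|_r\le p$ for $0<r<\delta$. Let $q\ge1$ be a power of $p$. Suppose that the pull-back of $\lambda\,\dd x/x$ under $x=w^q$ is $\dd H+\kappa\,\dlog u$, where $\kappa\in\Z_{(p)}$ and $H,u$ are bounded Laurent series on a thin annulus. Then
\begin{equation}\label{eq:polar}
\Big|H^--\sum_{-2/\delta\le n<0}\frac{\lambda_n}{n}\,w^{qn}\Big|<1.
\end{equation}
Moreover $\lambda_0\in K_0$, and $\lambda_n$ is at distance at most $\max(1,|H|)$ from $K_0$ if $n>0$, and from $0$ if $n<0$.
\end{lem}

\begin{proof}
Since $e<p-1$, in the completed field of Laurent series we have $u=c\,u_0\exp(\eta)$ with $c\in K$, $u_0$ a unit of $\calO_{K_0}((w))$, and $|\eta|<1$. Write $H+\kappa\eta=\sum h_lw^l$. As $wu_0'/u_0\in\calO_{K_0}[[w]]$, we obtain $\lambda_n-nh_{qn}\in K_0$ for $n\ge0$. We also obtain $\lambda_n=nh_{qn}$ for $n<0$, and $h_l=0$ if $l<0$ and $q\nmid l$.

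It remains to note that for $n<0$ we have $|\lambda_n|\le p^{1+\delta n}$ and $v_p(n)\le-n/p\le-\delta n/2$. Thus $|\lambda_n/n|<1$ when $n<-2/\delta$.
\end{proof}

\subsection{A maximum principle}

\begin{prop}\label{propmax}
Let $M$ be admissible of rank $\mu$ on the punctured open unit disk. Assume that $s(M,r)<1$ for all $r>0$, that $f(M,r)=0$ for large $r$, and that $M$ has complexity at most $N$. Let $g_1,\ldots,g_J\in x\calO_K[[x]]$ be such that every coefficient of every $g_j-g_{j'}$ is zero or a unit. Put
$$\Psi(r)=\max_E\,\min_j\ s\big(E\otimes\calL(-g_j/p)\big),$$
where $E$ runs through the irreducible constituents of $M$ over the completion for $|\cdot|_r$. If $p/e$ exceeds an effective constant depending only on $\mu$ and $N$, then
$$\sup_{r>0}\Psi(r)=\limsup_{r\to0}\Psi(r).$$
\end{prop}

\begin{proof}
The constants implied by $O(\cdot)$ depend effectively on $\mu$ and $N$. All our extensions of $K$ have ramification index $O(e)$. An irreducible module has all its radii equal, so $\Psi$ can be computed after extension of constants and tame pull-back.

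\medskip
\noindent{\em Step 1: local formulas for $\Psi$.}
Between two breaks of $\Gamma$, let $\lambda_a\,\dd x/x$ be mean forms of the blocks for the threshold $\eps$. By \eqref{eq:mean},
\begin{equation}\label{eq:psi}
\Psi(r)=\max_a\min_j\log^+|\lambda_a-g_j/p|_r .
\end{equation}

Let $r_0$ be a break and $\xi$ the corresponding point. By \eqref{eq:breaks}, after a bounded extension of $K$ we can rescale $x$ to a coordinate $X$ for which $\xi$ is the Gauss point. The blocks at $\xi$ are defined over a reduced tame extension $F$, with residue curve $\Sigma$, and have mean forms $\lambda_a\,\dd X/X$. Along any point $y\in\Sigma$, the numbers $s(\End M_a)$ tend to $0$ as one approaches $\xi$. Taking $y$ above $X=0$ or $X=\infty$, we see that \eqref{eq:psi} holds near $r_0$ up to an error $o(1)$. The error vanishes near $r_0$ if $\Psi(r_0)>0$.

Thus $\Psi$ is continuous, and it vanishes for large $r$. Assume the proposition is false. Then $\Psi$ has a maximum $\psi>0$, and there is a smallest $r_0>0$ where it is attained. Fix a block $a$ such that $\min_j|\lambda_a-g_j/p|_{r_0}=p^\psi$.

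Suppose that $r_0$ is not a break. For $r<r_0$ close to $r_0$, some $j$ satisfies
$$|\lambda_a-g_j/p|_r<p^\psi\le|\lambda_a-g_j/p|_{r_0}.$$
So a monomial of $\lambda_a-g_j/p$ which dominates at $r_0$ has negative degree. This monomial occurs in $\lambda_a-g_{j'}/p$ for every $j'$. Hence $\Psi>\psi$ just after $r_0$, which is absurd.

Therefore $r_0$ is a break, and we use the notation $X,F,\Sigma$ above. Fix $j$ with $|\lambda_a-g_j/p|=p^\psi$, and $\varpi\in K$ with $|\varpi|=p^{-\psi}$. Let $\ell\in k(\Sigma)^\times$ be the reduction of $\varpi(\lambda_a-g_j/p)$.

At $r_0$, each non-zero difference $g_{j'}-g_j$ is dominated by its lowest monomial, whose coefficient is a unit. So if $|(g_{j'}-g_j)/p|\le p^\psi$, the reduction of $\varpi(g_{j'}-g_j)/p$ is $\gamma X^\nu$ with $\gamma\in k$. Here $\nu=(1-\psi)/r_0$ if this number is a positive integer; otherwise $\gamma=0$ and we set $\nu=1$. The exponent $\nu$ is independent of $j'$, and $\nu=O(e)$ by \eqref{eq:breaks}.

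\medskip
\noindent{\em Step 2: the poles of $\ell$.}
Let $y\in\Sigma$ lie above $X=\infty$. Since $\Psi(r)<\psi$ for $r<r_0$, there is $j'$ such that $|\lambda_a-g_{j'}/p|<p^\psi$ at points arbitrarily close to $\xi$ in the direction $y$. At $\xi$ this norm is at most $p^\psi$ by continuity, and at least $p^\psi$ by the choice of $a$. Therefore
\begin{equation}\label{eq:infty}
\mbox{for some $\gamma\in k$, the function $\ell-\gamma X^\nu$ is non-zero and vanishes at $y$.}
\end{equation}
If $y$ lies above $X=0$, the same argument with $\Psi(r)\le\psi$ shows that $\ell$ is regular at $y$.

Let $y$ lie above $c\neq0,\infty$. The module $M\otimes\calL(-g_j/p)$ is defined on the whole residue disk of $c$. Consider a block $a'$ with $|\lambda_{a'}-g_j/p|>1$. At small depth $t$ in the direction $y$, it contributes to the $f_i$ of this module the value
$$\eps+\log|\lambda_{a'}-g_j/p|-t,$$
with multiplicity its rank, the norm being taken at that point.

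Suppose $|\lambda_{a'}-g_j/p|>p^\psi$ at $\xi$. As $\Psi(r_0)=\psi$, the leading term of $\lambda_{a'}-g_j/p$ is that of some $(g_{j'}-g_j)/p$. It is a monomial in $X$, hence a unit at $y$, and the contribution of $a'$ has slope $-1$. Let $i-1$ be the total rank of these blocks. If $\ell$ had a pole at $y$, the contribution of $a$, and hence $f_i$, would have slope greater than $-1$. Then $\sigma_c>-i$, contrary to (R3). We have shown that
\begin{equation}\label{eq:finite}
\mbox{$\ell$ is regular at every point of $\Sigma$ not above $X=\infty$.}
\end{equation}

\medskip
\noindent{\em Step 3: $\ell$ has a primitive whose poles have order less than $p$.}
We first bound the complexity of $M$ on the residue disk of $c\ne0,\infty$. Near $\xi$ in this direction, the function $\Gamma$ of that disk equals $\Phi_i(\End M)-i\eps$, where $i=0$ or $f_i>\eps$. On the central segment, $\Phi_i-i\eps\le\Gamma$ with equality at $r_0$, so $\sigma_0\le0$ and $\sigma_\infty\le N$. Then (R3) gives $\sigma_c\ge-N-\mu^2$.

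By \eqref{eq:breaks} and \eqref{eq:persist}, in every direction $y\in\Sigma$ the block $M_a$ extends to an annulus of width $\delta$ with $1/\delta=O(e)$. This requires a bounded Kummer substitution and a bounded extension of $K$, made for each $y$ separately. We have $s(M)<1$ on this annulus, by assumption or by monotonicity. So a mean form of the block has norm at most $p$ there.

By (T) and Lemma \ref{lemprim}, $\lambda_a\,\dd X/X=\dd H+\kappa\,\dlog u$ with $\kappa\in\Z_{(p)}$. Apply Lemma \ref{lempolar} with $q=1$. It gives $n_0=O(e)$ such that, at every $y$, the coefficient of $w^{-n}$ in $H$ has norm less than $1$ for all $n>n_0$.

The primitive $\tilde g$ defined by $\theta\tilde g=g_j/p$ and $\tilde g(0)=0$ has the same property. Indeed its terms of degree greater than $2/r_0$ have norm less than $1$ at $\xi$. Put $H_1=H-\tilde g-c_1$, with $c_1\in K$ chosen to minimize $|H_1|$. Since $|\kappa\,\theta u/u|\le1$, we have $|H_1|\ge|\theta H_1|=p^\psi>1$. The normalized reduction $h$ of $H_1$ is non-constant, and its poles have order at most $n_0<p$. So $h$ is not a $p$-th power, $\theta h\neq0$ and $|H_1|=p^\psi$. Normalizing by $\varpi$, we get $\theta h=\ell$.

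\medskip
\noindent{\em Step 4: the contradiction.}
A pole of order less than $p$ gives a pole of order at least $2$ of the differential. Now $\dd h=\ell\,\dd X/X$, so by \eqref{eq:finite} the function $h$ is regular away from $X=\infty$. At a point $y$ above $\infty$, \eqref{eq:infty} shows in the same way that $h-\gamma X^\nu/\nu$ is regular; here we use $\nu\,\mu!<p$.

Therefore $\ell-\nu h$ has no pole on $\Sigma$ and is constant, whence $\theta\ell=\nu\ell$. So $\ell X^{-\nu}$ is a $p$-th power. Its poles lie above $X=0$ and have order at most $\nu\,\mu!<p$, so it is constant. Evaluating it at $y$ gives $\ell=\gamma X^\nu$, which contradicts \eqref{eq:infty}.
\end{proof}

\subsection{Conclusion of the proof}

The implied constants now depend on $\mu$ and $d$. The points of $S$ have distinct reductions, so they are rational over an unramified extension $K$ of $\K_v$. The module $V$ of $L$ extends to $\mathbb P^1\setminus S$, and it is admissible by Proposition \ref{propgeo}. Let $\xi$ be the Gauss point, and suppose that
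$$0<f(V,\xi)<1+\eps=p\eps .$$

In each residue disk we choose a center, which is the point of $S$ if there is one. The singularities are regular with rational exponents. So close to the center, $V$ is a successive extension of modules $\calL(\alpha)$ with $\alpha\in\Q$ \cite[\S13.2]{Ked}, and $f(V,r)$ is a constant, equal to $0$ or at least $1+\eps$. By convexity it is $0$, and $f(V,r)<f(V,\xi)$ for all $r>0$.

Let $q\ge1$ be the power of $p$ such that $\eps<qf(V,\xi)\le p\eps$. Let $V_I$ be the blocks of $V$ at $\xi$ for the threshold $\eps/q$. They are defined over a reduced tame extension $F$, with residue curve $\Sigma$. By (T) and Lemma \ref{lemprim}, they have mean forms
$$\beta_I=\dd H_I+\kappa_I\,\dlog u_I,\qquad\kappa_I\in\Z_{(p)} .$$
We subtract from each $H_I$ a constant so that $|H_I|$ is minimal, and put $\Lambda=\max_I|H_I|$.

If $\Lambda<1$, then every $\exp(H_I)$ converges, since $e<p-1$. Every $\calL(\beta_I)$ is then solvable, and \eqref{eq:mean} gives $f(V,\xi)\le\eps/q$, which is false. Hence $\Lambda\ge1$. Choose $I_0$ with $|H_{I_0}|=\Lambda$. The normalized reduction of $H_{I_0}$ is non-constant, so it has a pole $y\in\Sigma$. In the parameter $w$ at $y$, we have $|H_{I_0}^-|=\Lambda$.

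Pull $V$ back to the punctured disk with coordinate $w$. By (R5), it is the pull-back under $x=w^q$ of an admissible module $M$ on the punctured unit disk, with $s(M,r)<1$ for all $r>0$ and $f(M,r)=0$ for large $r$.

Let us bound the complexity of $M$. If the initial slope of its function $\Gamma$ is not zero, then by (R5) it equals $l\sigma_c$. Here $l\le\mu!$ is the ramification index of $y$, and $\sigma_c$ is the slope of $\Phi_i(\End V)$ at $\xi$ in the direction below $y$, for some $i$ with $f_i(\End V,\xi)\ge\eps/q$. The slope of this $\Phi_i$ is at most $0$ in every direction, and at most $-i$ in all but $d$ of them. So (R3) gives $\sigma_c\ge-d\mu^2$, and the complexity is $O(1)$.

After replacing $w$ and $x$ by their $\mu!$-th roots and making a bounded extension of $K$, the module $M$ has blocks $M_a$ for the threshold $\eps$ on an annulus $0<r<\delta$, with $1/\delta=O(e)$. Let $\lambda_a\,\dd x/x$ be their mean forms, so that $|\lambda_a|_r<p$.

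The pull-back of $\bigoplus\End M_a$ has $f\le\eps/q$. By the argument that gave \eqref{eq:persist}, on a thin annulus each $V_I$ is the pull-back of a sum $M_I$ of blocks $M_a$. By (R5),
\begin{equation}\label{eq:small}
\lim_{r\to0}s(\End M_I,r)=0 .
\end{equation}

Let $\lambda_I=\sum_n\lambda_{I,n}x^n$ be the average of the $\lambda_a$ occurring in $M_I$, weighted by the ranks. The pull-back of $\lambda_I\,\dd x/x$ is a mean form of $V_I$. As units on a thin annulus are bounded, Lemma \ref{lempolar} applies to $\lambda_I$ and $H_I$. For $I=I_0$, Eq.~\eqref{eq:polar} gives an index $n<0$ with
\begin{equation}\label{eq:pole}
|\lambda_{I_0,n}|=\Lambda .
\end{equation}
In particular $\Lambda\le p^{1-\delta}<p$.

For any $I$ and $n>0$, the coefficient $\lambda_{I,n}$ is within $\Lambda$ of an element of $K_0$, which has norm at most $p$. So it is within $\Lambda$ of $g_{I,n}/p$, for some Teichm\"uller representative $g_{I,n}$. The constant term $\lambda_{I,0}$ lies in $K_0$ and has norm less than $p$, hence at most $1$. The terms of negative degree have norm at most $\Lambda$. The series $g_I=\sum_{n>0}g_{I,n}x^n$ therefore satisfy the assumption of Proposition \ref{propmax}, and
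$$|\lambda_I-g_I/p|\le\Lambda .$$

Let $\Psi$ be the function attached to $M$ and to the $g_I$. By the last inequality, \eqref{eq:mean} and \eqref{eq:small}, we have $\limsup_{r\to0}\Psi(r)\le\log\Lambda$. On the other hand, \eqref{eq:pole} shows that some $\lambda_a$ has a term of negative degree whose coefficient has norm at least $\Lambda$. By \eqref{eq:psi}, $\Psi(r)\ge\log\Lambda+r$ for $0<r<\delta$. This contradicts Proposition \ref{propmax}.

Each condition imposed on $p$ had the form $p>O(e_v)$ with an effective constant, so the alternative of Theorem \ref{th1} is proved. If the $B_i/B_\mu$ have Gauss norm at most $1$, then $f(V,\xi)\le\eps$ by (R1), and only $R_v(L)=1$ remains. This implies that the $p$-curvature is nilpotent \cite[Chapter III]{DGS}.\qed

\section{Proof of Theorem \ref{th2}}\label{sec4}

Let $\bH$ be as in the definition of the geometric rank. We prove that at {\em every} point $\xi$ of type 2,
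\begin{equation}\label{eq:unif}
f(\bH,\xi)\le-\log|C_m|_v .
\end{equation}
Optimality is checked in \S\ref{sec6}.

Let $D'\to D$ be the cover given by Proposition \ref{propgeo} and Lemma \ref{lemdisk}, with $p$-group $P$. We identify both disks with the open unit disk, over a complete discretely valued field $\Omega$ with perfect residue field. Let $T$ be the representation of $P$ on the horizontal sections of $\bH$ over $D'$.

\subsection{The character of $T$ is rational}

Choose a type 2 point $\zeta\in D$ near the boundary, with a single geometric preimage $\zeta'$. After enlarging $\Omega$, both are Gauss points of closed disks with radius in $|\Omega^\times|$, and $\calH(\zeta')/\calH(\zeta)$ has Galois group $P$.

As in Proposition \ref{propgeo}, $\bH\otimes\calH(\zeta)=D_{\rm dR}(\mathbb V)$ for a de Rham representation $\mathbb V$. Over $\calH(\zeta')$ the connection is trivial, that is, $\mathbb V$ is horizontal de Rham. By Ohkubo's horizontal monodromy theorem \cite{Ohkubo}, such a representation becomes horizontal semi-stable after a finite extension of the constants $\Omega$. This extension changes neither $P$ nor the character of $T$.

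The invariants of $\mathbb B^\nabla_{\rm st}\otimes\mathbb V$ under the Galois group of $\calH(\zeta')$ then give a $P$-stable form of $T$ over the maximal absolutely unramified subfield $\Omega_0$ of $\Omega$. So the character of $T$ takes its values in $\Omega_0\cap\Q(\mu_{p^\infty})=\Q$.

\subsection{Splitting the cover}

Let $T_1$ be a non-trivial absolutely irreducible constituent of $T$. All its Galois conjugates occur in $T$, and their dimensions add up to at most $m$. The Schur index of $T_1$ is $1$ if $p$ is odd, and at most $2$ if $p=2$ \cite{Roq}. So the simple $\Q[P]$-module containing $T_1$ has dimension at most $m$, or $2m$ if $p=2$.

By the Ritter-Segal theorem (see \cite{Bouc}), this simple module is the kernel of $\Q[P/B]\to\Q[P/B']$ for some subgroups $B\subset B'$ with $[B':B]=p$. If $[P:B]=p^k$, its dimension is $p^{k-1}(p-1)$. Hence $p\le m+1$ and $k\le k_p$. It is now enough to split the cover $D'/B\to D$ over the disk of radius $p^{-k-\eps}$ around $0$.

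The quotient $D'/B$ is an open disk. Centering it at any preimage of $0$, we write the cover as $\phi(X)=\sum_{j\ge1}\phi_jX^j$ with $|\phi_{p^k}|=1$. As $\phi'$ has no zero, $|j\phi_j|\le|\phi_1|$ for all $j$. This gives $|\phi_1|\ge p^{-k}$. It also shows that the linear term dominates for $|X|<p^{-\eps}$. So $\phi$ maps this disk isomorphically onto a disk of radius at least $p^{-k-\eps}$, which proves \eqref{eq:unif}.\qed

\section{Proof of Theorem \ref{th3}}\label{sec5}

By \eqref{eq:FR}, there is $b_0$ such that $|D_{bn+b_0}^{\mu-1}a_n|_v\le1$ for all $n$, except at finitely many places. Moreover $|D_{bn+b_0}|_v\le p/n$. So it suffices to prove, for each place $v$, that
\begin{equation}\label{eq:goal}
|C^na_n|_v=O(n^{\mu-1}).
\end{equation}

Let $\widetilde V$ be the pull-back of $V$ under $z=x^b$; its exponents at $0$ are integers. We need a variant of the Christol-Dwork estimate used in \cite{FR}, with exponent $\mu-1$ at all primes.

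\begin{lem}\label{lemgrowth}
Assume that $\widetilde V$ is solvable at the Gauss point of radius $\rho$, and that $\rho^b\le|\alpha|_v$ for all $\alpha\in S\setminus\{0,\infty\}$. Then $|a_n|_v\,\rho^{bn}=O(n^{\mu-1})$.
\end{lem}

\begin{proof}
In a suitable basis, $\widetilde V$ is a system $\theta Y=AY$, where $A$ is rational with no pole in $|x|<\rho$ and $N=A(0)$ is nilpotent. It has a solution $Y=U(x)x^N$ with $U=\sum U_lx^l$ and $U_0=I$. The series $g(x^b)$ is a combination of the entries of $U$, whose coefficients are rational functions with no pole in $0<|x|<\rho$. So it is enough to bound $U_l$.

Define $A_n$ by $\binom\theta nY=A_nY$. These matrices have no pole in $|x|<\rho$. By the Dwork-Robba bound, their Gauss norms of radius $\rho$ are $O(n^{\mu-1})$. For $h\ge1$ put
$$c_n=p^{-h}\sum_{\zeta^{p^h}=1}(\zeta-1)^n .$$
This is the constant coefficient of $(X-1)^n$ modulo $X^{p^h}-1$, hence a multiple of $p^{\lfloor n/p^h\rfloor}$. Since the $p$-adic logarithm of $\zeta$ is zero, $\sum_nc_n\binom{l+N}n$ equals $I$ if $p^h\mid l$, and $0$ otherwise. Therefore
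$$\Big(\sum_nc_nA_n\Big)U=\sum_{p^h\mid l}U_lx^l\equiv I\pmod{x^{p^h}}.$$
The matrix $\sum c_nA_n$ has norm $O(p^{h(\mu-1)})$. So the $l$-th coefficient of $U^{-1}$ is $O(l^{\mu-1}\rho^{-l})$. Applying this to the dual system gives the same bound for $U$.
\end{proof}

\noindent{\em Proof of $(i)$.} If $v\nmid\Delta$, then $R_v(L)=1$ and the non-zero roots of $B_\mu$ are units. Lemma \ref{lemgrowth} applies with $\rho=1$.

Let $v\mid\Delta$. Up to a power of $z$, we have $L=\sum_{i\ge0}z^iQ_i(z\frac{\dd}{\dd z})$ with $Q_i\in\calO_\K[X]$. The indicial polynomial $Q_0$ has degree $\mu$, leading coefficient $q_0$ and rational roots. The recurrence $Q_0(n)a_n=-\sum_{i\ge1}Q_i(n-i)a_{n-i}$ gives, for $n_1$ large enough,
$$|a_n|_v=O\Big(\prod_{n_1<l\le n}|Q_0(l)|_v^{-1}\Big)\le|q_0|_v^{-n}\,p^{\mu n/(p-1)}\,n^{O(1)} .$$
Since $|\Delta^{\mu+2}|_v\le|q_0|_v\,p^{-\mu-1}$, we obtain \eqref{eq:goal}.

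\medskip
\noindent{\em Proof of $(ii)$.} The module $\widetilde V$ also has geometric rank at most $m$. It has no singularity in $0<|x|<\rho_0=|\Delta_0|_v^{1/b}$. At radius $\rho_0$, Eq.~\eqref{eq:unif} gives $\Phi_\mu\le-\mu\log|C_m|_v$.

The function $\Phi_\mu$ is convex, has integer slopes and vanishes near $x=0$. So its slope is at most $-1$ as long as it is positive, and it vanishes at radius $\rho=\rho_0|C_m|_v^\mu$. Lemma \ref{lemgrowth} gives \eqref{eq:goal}. If $0\notin S$, then $b=1$, and by (R3) the slope of $f_1$ is at most $-1$ while $f_1>0$. We may then take $\rho=\rho_0|C_m|_v$.\qed

\section{Working out some examples}\label{sec6}

The operator $pz\frac{\dd}{\dd z}-1$ annihilates $z^{1/p}$ and has radius $p^{-p/(p-1)}$ at $p$. So the second alternative of Theorem \ref{th1} occurs, with equality. The operator $(1+pz)\frac{\dd}{\dd z}-1$ annihilates $(1+pz)^{1/p}$. It satisfies the assumption on Gauss norms, but its radius is $p^{-1/(p-1)}$. Here the singularities $-1/p$ and $\infty$ have the same reduction, so the assumption on $S$ cannot be dropped.

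For Theorem \ref{th2}, take an abelian variety with complex multiplication by $\Z[\mu_{p^k}]$, with $p$ odd, and twist it by the Kummer cover of degree $p^k$. The first cohomology of this family has rank $p^{k-1}(p-1)$. It contains the equation of $z^{1/p^k}$, whose radius is $p^{-k-1/(p-1)}$. This proves the optimality statement.

The series $\sum_n\frac{(5n)!}{n!^5}(z/5^5)^n$ is a period of the mirror quintic family, with $S=\{0,1,\infty\}$, $b=1$ and $m=\mu=4$. Theorem \ref{th3}$(ii)$ gives $C=C_4^4=2^{20}\,3^6\,5^5$, and the same constant serves for every geometric operator with these data. The factor $5^5$ cannot be lowered, because $(5n)!/n!^5$ has $5$-adic valuation $1$ when $n$ is a power of $5$.

Consider finally the operators of Dwork's accessory parameter problem \cite{Beu02},
$$L=z(z^2+Az+B)\Big(\frac{\dd}{\dd z}\Big)^2+(3z^2+2Az+B)\frac{\dd}{\dd z}+z-\lambda,$$
with $A,B,\lambda\in\Z$ and $B(A^2-4B)\ne0$. Suppose the $p$-curvature is not nilpotent for one prime $p>c(2,4)$ which does not divide $B(A^2-4B)$. Then by Theorem \ref{th1}, $L$ is not geometric.

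The triple $(A,B,\lambda)=(11,-1,-3)$ gives the operator of Ap\'ery's numbers for $\zeta(2)$. It is the Picard-Fuchs operator of a family of elliptic curves \cite{Beu83}, so $m=2$ and $C_2=48\sqrt3$. Its singularities $\alpha=(-11\pm5\sqrt5)/2$ collide modulo $5$, and yet its radius at $5$ is $1$ by Theorem \ref{th2}. These two points are units, and their difference is $5\sqrt5$. So for any solution $\sum V_n(z-\alpha)^n\in\Qbar[[z-\alpha]]$ at either of them, the numbers
$$c_0\,D_{n+b_0}\,\big(2^8\,3^3\,5\sqrt5\big)^n\,V_n$$
are algebraic integers for suitable $b_0$ and $c_0$. No formula for $V_n$ is needed.

\medskip
\noindent Keywords: $G$-functions, Picard-Fuchs equations, $p$-curvature, $p$-adic differential equations, Eisenstein constant.

\medskip
\noindent MSC 2020: 11J91, 12H25, 14F30.

\end{document}
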